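\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\isom}{\xrightarrow{\,\sim\,}}

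\begin{document}

\title{Pro-$p$ Galois groups and isomorphisms of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime and $k$ an imaginary quadratic field. We show that every isomorphism between open subgroups of the maximal pro-$p$ Galois group of $k$ comes from a field isomorphism. Moreover, under a mild condition on totally real subfields, the number fields having $k$ as their only imaginary quadratic subfield are told apart by their maximal $3$-step solvable pro-$p$ Galois groups. The fields need not contain the $p$-th roots of unity, even locally, and no form of Schanuel's conjecture is used.
\end{abstract}

\maketitle

\section{Introduction}
An old question asks how much one must know about the primes or the extensions of a number field in order to recognise it. The Dedekind zeta function is too little (Ga{\ss}mann \cite{Gas}), and so is the abelianized absolute Galois group (Onabe \cite{Ona}). The two kinds of information do suffice in combination \cite{CdSLMS}. In the sharp form due to Smit \cite{Smit}, the isomorphisms between two number fields correspond to the $L$-series preserving isomorphisms between their groups of characters of order dividing $p$, for any one prime $p$.

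If only group theory is allowed, the absolute Galois group suffices by the theorem of Neukirch and Uchida \cite{Neu, Uch}. So do its maximal $3$-step solvable quotient (Sa\"idi and Tamagawa \cite{ST}), its maximal pro-$\Sigma$ quotient for a set $\Sigma$ of primes of positive density (Shimizu \cite{Shi1}), and its maximal pro-$p$-by-cyclotomic quotient (Karshon and Shusterman \cite{KS}). Infinitely many primes divide the order of each of these groups. One would like a theorem that uses a single prime $p$, as Smit's does, and nothing but a group. The difficulty is that a pro-$p$ Galois group has no evident way of knowing the norm of a prime. Indeed, Koymans and Pagano \cite{KP} showed that two-step nilpotent quotients do not determine the field.

The closest work is a recent paper of Shimizu \cite{Shi2}. Assuming the weak $p$-adic Schanuel conjecture, he proves the Neukirch--Uchida theorem for maximal pro-$p$ Galois groups when $p=2$ or one of the fields has a complex place. He announces an unconditional proof for fields containing $\mu_p$. He also states the expectation that, under the hypotheses of his theorem, the $3$-step solvable pro-$p$ quotient already determines the field.

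In this paper we prove the $3$-step statement for extensions of an imaginary quadratic field, with no conjecture and without assuming that $\mu_p$ lies in the fields or in their completions at $p$. Put $K^{(0)}=K$, let $K^{(m+1)}$ be the maximal abelian pro-$p$ extension of $K^{(m)}$, and let $K^{(\infty)}$ be the union of these fields, which is the maximal pro-$p$ extension of $K$. Write $G_K^m=\Gal(K^{(m)}/K)$ and read $\infty+2$ as $\infty$. We need a condition on totally real subfields, called \emph{admissibility} (Definition~\ref{def:admissible}). A field that contains an imaginary quadratic field and is unramified at $p$ is admissible if, for instance, it is Galois over $\Q$ or has no subfield of odd degree greater than $1$.

\begin{theoremA}\label{thmA}
Let $p$ be an odd prime and let $K$ and $K'$ be admissible number fields that have exactly one imaginary quadratic subfield, the same for both. Let $1\le m\le\infty$ and let $\sigma\colon G_K^{m+2}\isom G_{K'}^{m+2}$ be an isomorphism. Then there is a field isomorphism
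\[
\iota\colon K^{(m)}\isom K'^{(m)},\qquad \iota(K)=K',
\]
which induces the same map $G_K^m\to G_{K'}^m$ as $\sigma$. It is unique if $m=\infty$. In particular, $G_K^3\simeq G_{K'}^3$ implies $K\simeq K'$.
\end{theoremA}

The classical theorem can be phrased as a statement about the open subgroups of $G_\Q$. In that form its pro-$p$ analogue holds over an imaginary quadratic field with no side condition.

\begin{theoremA}\label{thmB}
Let $p$ be an odd prime and $k$ an imaginary quadratic field. Every isomorphism between two open subgroups of $G_k^\infty$ is conjugation by a unique element of $\Gal(k^{(\infty)}/\Q)$. In particular, $\Out(G_k^\infty)=\Gal(k/\Q)$.
\end{theoremA}

It is reported in \cite{Shi2} that OpenAI has announced a proof of the weak $p$-adic Schanuel conjecture. Combined with Shimizu's theorem, this would also give Theorem~\ref{thmB} and the case $m=\infty$ of Theorem~\ref{thmA}. Finite $m$ is not treated in \cite{Shi2}, even conditionally. Our proofs are independent of the announcement: their only input from transcendence theory is the rank theorem of Waldschmidt and Masser \cite{Wal}.

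The argument starts, like those of Neukirch and of Sa\"idi and Tamagawa, with a bijection $\phi$ between the primes of norm $1$ modulo $p$. As in \cite{Shi2}, where the idea is credited to Takahashi, we then compare the values of $p$-adic characters at corresponding primes. The resulting relations between logarithms are not linear. We get around this in two steps, both resting on the description of the primes at which a $p$-adic character vanishes, which goes back to Emsalem \cite{Ems}. First we study the ramification of the finite order characters that vanish on such a set of primes. This shows that $\phi$ respects the relation of lying over the same rational prime, so that $\sigma$ descends to an \emph{automorphism} over the quadratic subfield. An automorphism can be iterated, and a whole orbit of primes lies among the zeros of finitely many characters. This forces the orbits to be finite, and the eigenvalues that matter to be roots of unity. The six exponentials theorem then recovers the residue characteristics.

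One quadratic field can be recognised group-theoretically. This gives a statement for fields of any signature, in which no subfield has to be known in advance.

\begin{cor}
Let $p\equiv 3 \bmod 4$ be a prime. Let $F$ and $F'$ be number fields that are unramified at $p$ and satisfy condition \textup{(2)} of Definition~\ref{def:admissible}, for example Galois extensions of $\Q$ unramified at $p$. If
\[
\Gal\big(F(\sqrt{-p})^{(3)}/F\big)\simeq \Gal\big(F'(\sqrt{-p})^{(3)}/F'\big),
\]
then $F\simeq F'$.
\end{cor}

We do not prove the pro-$p$ Neukirch--Uchida theorem in full. Our method does not separate two arbitrary imaginary quadratic fields, and it says nothing about $G_K^\infty$ for totally real $K$; see Remark~\ref{rem:limits}.

\section{Preliminaries}
Throughout, $p$ is an odd prime. We fix $\Qbar\subset\Cp$, and number fields are subfields of $\Qbar$. Homomorphisms of profinite groups are continuous, ``prime'' means finite prime, and ``almost all'' means all but finitely many. For a number field $L$ we write $G_L$ for its absolute Galois group and $\Sigma_L$ for the set of embeddings $L\to\Qbar$, on which $G_\Q$ acts transitively.

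Rational primes other than $p$ are denoted by $q$, primes of number fields by $u$ and $v$, and primes of $\Qbar$ by $\fP$. If $v$ is a prime of $L$, and $v$ and $\fP$ lie over the same $q$, put
\[
O(v,\fP)=\{\tau\in\Sigma_L:\tau^{-1}\fP=v\}.
\]
Then $O(v,\gamma\fP)=\gamma O(v,\fP)$ for $\gamma\in G_\Q$. If $q$ is unramified in $L$, these sets are the cycles on $\Sigma_L$ of a Frobenius element at $\fP$. If $q$ splits completely in $L$, we call $v$ \emph{totally split} and write $O(v,\fP)=\{\tau(v,\fP)\}$.

\subsection*{Pro-$p$ extensions}
We use the notation $G^m$ for local fields as well.

\begin{lemma}\label{lem:GW}
For a finite set $T$ of primes of $L$, the map $\prod_{v\in T}G^1_{L_v}\to G^1_L$ is injective. For every $v$ and every $m\le\infty$, the map $G^m_{L_v}\to G^m_L$ is injective.
\end{lemma}

\begin{proof}
The first statement is dual to the Grunwald--Wang theorem \cite[Ch.\ X, Thm.\ 5]{AT}, which has no special case for odd $p$. The second follows by induction on $m$, applying the first to the number fields contained in $L^{(m-1)}$.
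\end{proof}

Write $H^i(\,\cdot\,)$ for cohomology with coefficients in $\Z/p$. The group $G^\infty_{L_v}$ is free if $\mu_p\not\subset L_v$, and a Demushkin group otherwise \cite[Ch.\ VII, \S5]{NSW}. For a Demushkin group, $H^2$ has order $p$, restricts to zero on every proper closed subgroup, and vanishes for closed subgroups of infinite index.

We call $v$ \emph{tame} if $Nv\equiv1\bmod p$. In $L^{(\infty)}/L$ this property passes up and down between primes of finite subextensions. For tame $v$ the group $G^\infty_{L_v}$ is the metabelian group $\Z_p\rtimes\Z_p$. Its inertia subgroup is its only closed normal subgroup with quotient $\Z_p$, and the action on the inertia subgroup is by the cyclotomic character.

We also need the following standard consequence of the Hasse principle for the Brauer group. A proof is given in \cite[Lemma 1.2]{Shi2}.

\begin{lemma}\label{lem:hasse}
For a closed subgroup $J$ of $G_L^\infty$, the map $H^2(J)\to\prod_w H^2(J\cap D_w)$ is injective. Here $D_w$ runs through the decomposition groups of the primes $w$ of $L^{(\infty)}$. \qed
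\end{lemma}

\subsection*{$p$-adic characters}
Let $\cU=\{x\in\Qbar:|x|_p=1\}\otimes\Q$. The $p$-adic logarithm is injective on $\cU$, and we denote its image by $\cL$. Put
\[
X(L)=\Hom(G_L,\Cp)=\Hom(G_L^1,\Q_p)\otimes_{\Q_p}\Cp ,
\]
where $\Cp$ is the additive group. Every $f\in X(L)$ is unramified outside $p$. For $v\nmid p$ we write $f(v)$ for its value on the Frobenius element, and set
\[
f[v]=f(v)/\log Nv .
\]
Choose $\pi_v\in L^\times\otimes\Q$ with divisor $v$. By class field theory (see \cite[\S2]{Shi2}) there is an isomorphism $f\mapsto c_f$ from $X(L)$ onto the space of functions $c\colon\Sigma_L\to\Cp$ with $\sum_\tau c(\tau)\log\tau x=0$ for all units $x$ of $L$, such that
\begin{equation}\label{eq:value}
f(v)=\sum_{\tau\in\Sigma_L}c_f(\tau)\log\tau\pi_v .
\end{equation}
The constant function $1$ corresponds to the logarithm $\ell$ of the cyclotomic character.

An embedding $\iota\colon E\to L$ gives an injection $\iota_*\colon X(E)\to X(L)$ with $c_{\iota_*f}(\tau)=c_f(\tau\iota)$. For an inclusion this is restriction to $G_L$. We then regard $X(E)$ as a subspace of $X(L)$, and we have $f[u]=f[u\cap E]$. For an automorphism $h$ of $L$ it is the conjugation action, and $(h_*f)(hv)=f(v)$.

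\begin{definition}
Let $Y\subseteq X(L)$ be a subspace. Call $\tau_1,\tau_2\in\Sigma_L$ \emph{$Y$-equivalent} if $c_f(\gamma\tau_1)=c_f(\gamma\tau_2)$ for all $f\in Y$ and $\gamma\in G_\Q$. This relation is $G_\Q$-stable, so its classes are the fibres of restriction to a subfield $\Q(Y)$ of $L$. It is the smallest subfield $E$ with $Y\subseteq X(E)$.
\end{definition}

If $\Q(Y)=E$, an embedding $\iota$ of $E$ is determined by the restriction of $\iota_*$ to $Y$. If $E$ is totally imaginary, then $\dim X(E)>[E:\Q]/2$ by Dirichlet's unit theorem, and hence
\begin{equation}\label{eq:generates}
\Q(X(E))=E .
\end{equation}
In that case $\Aut(E)$ acts faithfully on $X(E)$.

\subsection*{Zeros of $p$-adic characters}
We use the following weak form of the theorem of Waldschmidt and Masser (\cite[Th\'eor\`eme 2.1.p]{Wal}; see \cite{Das} for an exposition).

\begin{theorem}\label{thm:WM}
If an $a\times b$ matrix $M$ with entries in $\cL$ has rank less than $ab/(a+b)$, then $x^{t}My=0$ for some non-zero $x\in\Q^a$ and $y\in\Q^b$.
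\end{theorem}

The next two lemmas are variants of results of Emsalem \cite{Ems}. We prove them in the form that we need.

\begin{lemma}\label{lem:transfer}
For every $c\in\Cp^d$ there is a finite set $S$ of rational primes with the following property. If $x_1,\dots,x_d\in\cU$ satisfy $\sum c_i\log x_i=0$, then $\sum c_i\,\ord_\fP(x_i)=0$ for every $\fP$ not lying over $S$.
\end{lemma}

\begin{proof}
Let $\Lambda=\{y\in\cL^d:\sum c_iy_i=0\}$, and let $D$ be the space of rational linear forms whose image on $\Lambda$ has finite dimension over $\Q$. The values of a basis of $D$ on $\Lambda$ are logarithms of $S$-units for one finite set $S$. It therefore suffices to show that $c\in D\otimes\Cp$.

After a rational change of coordinates, $D$ is spanned by the last $d-a$ coordinates. Suppose that $(c_1,\dots,c_a)\neq0$. Let $\Lambda_0\subseteq\cL^a$ be the subspace of $\Lambda$ on which $D$ vanishes. It has finite codimension in $\Lambda$, so every non-zero $x\in\Q^a$ has infinite-dimensional image on $\Lambda_0$.

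Let $\cL_0\subset\cL$ be a finite-dimensional subspace. View each $y\in\Lambda_0$ as a linear map $\Q^a\to\cL/\cL_0$, and choose $y$ of maximal rank. If $y(x)=0$ with $x\ne0$, choose $z\in\Lambda_0$ with $z(x)$ outside the image of $y$. Then $y+tz$ has larger rank than $y$ for almost all $t\in\Q$, which is impossible. So the coordinates of $y$ are linearly independent modulo $\cL_0$.

By induction we obtain, for every $b$, an $a\times b$ matrix with columns in $\Lambda_0$ whose $ab$ entries are linearly independent over $\Q$. Its rank is at most $a-1$. For $b>a(a-1)$ this contradicts Theorem~\ref{thm:WM}.
\end{proof}

\begin{lemma}\label{lem:zeros}
Let $f\in X(L)$.
\begin{enumerate}
\item For almost all $v$, we have $f(v)=0$ if and only if $\sum_{\tau\in O(v,\fP)}c_f(\tau)=0$ for all $\fP$ of the same residue characteristic as $v$.
\item If $f\neq0$, then $f$ vanishes at only finitely many totally split primes.
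\item Let $f_1\in X(L_1)$ for a second number field $L_1$. For almost all $q$ that split completely in $L$ and $L_1$, an equality $f(v)=f_1(v_1)$ with $v$ and $v_1$ over $q$ implies
\[
c_f(\tau(v,\fP))=c_{f_1}(\tau(v_1,\fP))\quad\text{for all }\fP\mid q .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be unramified in $L$, and normalise $\ord_\fP(q)=1$. Then $\tau\mapsto\ord_\fP(\tau\pi_v)$ is the indicator function of $O(v,\fP)$. So (3) and the ``only if'' part of (1) follow from \eqref{eq:value} and Lemma~\ref{lem:transfer}. For totally split $v$, the embedding $\tau(v,\fP)$ runs through $\Sigma_L$ as $\fP$ varies, which gives (2).

For the ``if'' part, let $N$ be the normal closure of $L$. The divisor map from $\mathcal{O}_N[1/q]^\times\otimes\Q$ onto the space of $\Q$-divisors of $N$ supported over $q$ has a $\Gal(N/\Q)$-equivariant section $s$. The element $s(v)$ is fixed by $\Gal(N/L)$, so we may take $\pi_v=s(v)$. The hypothesis says that $\sum_\tau c_f(\tau)\otimes\tau(v)$ is the zero divisor. Applying $\log\circ\, s$ gives $f(v)=0$.
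\end{proof}

\begin{lemma}\label{lem:embedding}
Let $Y\subseteq X(E)$ satisfy $\Q(Y)=E$, and let $\theta\colon Y\to X(L)$ be linear. Suppose that over infinitely many $q$ there are totally split primes $v$ of $E$ and $u$ of $L$ with $(\theta f)(u)=f(v)$ for all $f\in Y$. Then $\theta=\iota_*|_Y$ for a unique embedding $\iota\colon E\to L$.
\end{lemma}

\begin{proof}
Take $q$ large, fix $\fP\mid q$, and put $\rho=\tau(v,\fP)$ and $\tau=\tau(u,\fP)$. Lemma~\ref{lem:zeros}(3), applied to a basis of $Y$, gives
\[
c_{\theta f}(\gamma\tau)=c_f(\gamma\rho)\qquad(f\in Y,\ \gamma\in G_\Q).
\]
If $\gamma\tau=\tau$, then $\gamma\rho$ is $Y$-equivalent to $\rho$, hence equal to it. Thus $\rho(E)\subseteq\tau(L)$, and $\iota=\tau^{-1}\rho$ has the required property. Uniqueness holds because $\Q(Y)=E$.
\end{proof}

\section{Main theorem}
For a number field $K$, let $K^+$ be its maximal totally real subfield. Let $K^\odd\subseteq K^+$ be the largest subfield whose normal closure has odd degree.

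\begin{definition}\label{def:admissible}
A number field $K$ is \emph{admissible} if
\begin{enumerate}
\item it has an imaginary quadratic subfield $k$ such that $k(\mu_p)$ is linearly disjoint from the normal closure of $K^+$; and
\item $K^\odd$ is obtained from $\Q$ by a (possibly empty) tower of extensions of prime degree.
\end{enumerate}
\end{definition}

Condition (1) holds for every imaginary quadratic $k\subseteq K$ if $p$ is unramified in $K$, because then $k$ is the largest subfield of $k(\mu_p)$ that is unramified at $p$. Condition (2) holds if $K/\Q$ is Galois, because groups of odd order are solvable.

An isomorphism $\sigma\colon G_K^1\isom G_{K'}^1$ transports characters by $\sigma f=f\circ\sigma^{-1}$.

\begin{theorem}\label{thm:main}
Let $K$ and $K'$ be admissible, let $1\le m\le\infty$, and let $\sigma\colon G_K^{m+2}\isom G_{K'}^{m+2}$ be an isomorphism.
\begin{enumerate}
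\item There is a bijection $k\mapsto k^\sigma$ between the imaginary quadratic subfields of $K$ and those of $K'$ such that $\sigma X(k)=X(k^\sigma)$.
\item If $k^\sigma=k$ for some $k$, there is an isomorphism $\iota\colon K^{(m)}\isom K'^{(m)}$ with $\iota(K)=K'$ such that $\sigma(g)$ acts on $K'^{(m)}$ as $\iota g\iota^{-1}$, for all $g$. It is unique if $m=\infty$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thmA} is an immediate consequence.

\begin{proof}[Proof of Theorem~\ref{thmB}]
An open subgroup of $G_k^\infty$ is $G_K^\infty$ for a finite extension $K$ of $k$ inside $k^{(\infty)}$. The group $\Gal(k^{(\infty)}/\Q)$ is generated by the normal pro-$p$ subgroup $G_k^\infty$ and a complex conjugation. Hence $k$ is the only quadratic subfield of $K$, and the normal closure of $K^+$ has $p$-power degree. So $K$ is admissible, and Theorem~\ref{thmA} applies with $m=\infty$.
\end{proof}

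The rest of the paper proves Theorem~\ref{thm:main}, and we keep its notation and hypotheses. Section~\ref{sec:local} attaches a bijection of tame primes to $\sigma$. Section~\ref{sec:link} shows that this bijection keeps together the primes over a suitable rational prime. Part (1) is deduced in Section~\ref{sec:descent}. Part (2) and the Corollary are proved in Section~\ref{sec:field}.

\section{The bijection of tame primes}\label{sec:local}
Let $L$ be a finite extension of $K$ inside $K^{(m)}$, and let $L'\subseteq K'^{(m)}$ be the field that corresponds to it under $\sigma$. Since $L^{(1)}\subseteq K^{(m+1)}$, the map $\sigma$ induces isomorphisms $G_L^1\isom G_{L'}^1$ and $X(L)\isom X(L')$, which we also denote by $\sigma$. The next lemma adapts the local theory of \cite{Neu} and \cite{ST}; for $m=\infty$ see also \cite[\S1]{Shi2}.

\begin{lemma}\label{lem:local}
There are bijections $\phi$ from the tame primes of $L$ to those of $L'$, compatible with inclusions between the fields $L$, such that $\sigma$ maps the decomposition and inertia groups of $v$ in $G_L^1$ onto those of $\phi(v)$. Moreover $\sigma\ell=\ell$, and
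\begin{equation}\label{eq:label}
(\sigma f)[\phi(v)]=f[v]\qquad\text{for all } f\in X(L).
\end{equation}
\end{lemma}

\begin{proof}
Let a bar denote images in $G_K^{m+1}$ or $G_{K'}^{m+1}$. Let $w$ be a prime of $K^{(\infty)}$ over a tame prime. As $D_w$ is metabelian and $m+1\ge2$, Lemma~\ref{lem:GW} gives $D_w\simeq\overline{D}_w$. So $H=\sigma(\overline D_w)$ is a Demushkin group on two generators.

Let $J\subseteq G_{K'}^\infty$ be the preimage of $H$, and let $N$ be the kernel of $J\to H$. The image of $D_w$ in $G_K^{m+2}$ provides, through $\sigma$, a section of $J/[N,N]\to H$. Hence the transgression $H^1(N)^H\to H^2(H)$ is zero, and the inflation $H^2(H)\to H^2(J)$ is injective.

By Lemma~\ref{lem:hasse} there is a prime $w'$ such that $H^2(H)\to H^2(J\cap D_{w'})$ is non-zero. It follows that $J\cap D_{w'}$ surjects onto $H$, that it is open in $D_{w'}$, and that $\mu_p\subset K'_{v'}$ for the prime $v'$ below $w'$. If $v'$ divided $p$, the image of $D_{w'}$ in $G^1_{K'}$ would have $\Z_p$-rank $[K'_{v'}:\Q_p]+1\ge3$, by Lemma~\ref{lem:GW}. This is impossible, since the image of $H$ is open in it. So $v'$ is tame and $\sigma(\overline D_w)\subseteq\overline D_{w'}$.

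In the same way $\sigma^{-1}(\overline D_{w'})\subseteq\overline D_{w''}$ for some $w''$. Then $\overline D_w\subseteq\overline D_{w''}$, so $w$ and $w''$ lie over the same prime of $K$ by Lemma~\ref{lem:GW}. A closed subgroup of a profinite group is not properly contained in a conjugate of itself. Therefore $\sigma(\overline D_w)=\overline D_{w'}$.

The resulting isomorphism $D_w\simeq D_{w'}$ respects the inertia subgroups and the action on them, so it respects $\ell$. Intersect with the subgroups fixing $L$ and $L'$, and project to $G^1_L$ and $G^1_{L'}$. Distinct primes of $L$ have distinct decomposition groups in $G_L^1$, so $\phi(w\cap L)=w'\cap L'$ is a well-defined bijection. On the decomposition group of $v$ we have $f=f[v]\cdot\ell$, and \eqref{eq:label} follows. Finally $\sigma\ell-\ell$ vanishes at all tame primes, so it is zero by Lemma~\ref{lem:zeros}(2).
\end{proof}

\section{Primes over the same rational prime}\label{sec:link}
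Fix $r$ with $p^r>[K:\Q]$ and $p^r>[K':\Q]$, and put $R=\Z/p^r$. In this section we prove the following.

\begin{theorem}\label{thm:link}
The fields $K$ and $K'$ have the same degree. For almost all $q$ that split completely in $K(\mu_{p^r})$ there is a prime $q'$, completely split in $K'$, such that $\phi$ maps the primes of $K$ over $q$ onto the primes of $K'$ over $q'$.
\end{theorem}

\subsection*{Characters with prescribed zeros}
The definitions and the first lemma of this subsection apply to $K'$ as well as to $K$.

\begin{definition}
Let $f\in X(K)$.
\begin{itemize}
\item $W(f)$ is the group of $\chi\in\Hom(G_K,R)$ that vanish on the decomposition group of almost every tame $v$ with $f(v)=0$.
\item An \emph{$f$-cycle} is a cycle $O\subseteq\Sigma_K$ of some $g\in G_\Q$ such that $g^{\#O}$ fixes $\mu_p$ and $\sum_{\tau\in\gamma O}c_f(\tau)=0$ for all $\gamma\in G_\Q$.
\item $U(f)$ is the group of $a\in R^{\Sigma_K}$ whose sum over every $f$-cycle is zero.
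\end{itemize}
\end{definition}

The set of $f$-cycles is $G_\Q$-stable. By Lemma~\ref{lem:local} we have $\sigma W(f)=W(\sigma f)$.

Let $I_v\subset G_K^1$ be the inertia group of $v$. Put $\cI=\bigoplus_{v\text{ tame}}\Hom(I_v,R)$, and write $\cI=\bigoplus_q\cI_q$ according to residue characteristic. The restriction map
\[
\partial\colon\Hom(G_K,R)\to\cI
\]
has finite cokernel. Indeed, by class field theory the kernel and cokernel of $\prod_{v\text{ tame}}I_v\to G_K^1$ are finitely generated $\Z_p$-modules. The map $\sigma$ identifies $\cI$ with the corresponding group $\cI'$ for $K'$, sending the summand at $v$ to the summand at $\phi(v)$.

\begin{lemma}\label{lem:ramification}
There are subgroups $U_q(f)\subseteq\cI_q$ such that $\partial W(f)$ is a subgroup of finite index in $\bigoplus_qU_q(f)$. If $q$ splits completely in $K(\mu_{p^r})$, there is an isomorphism $\cI_q\simeq R^{\Sigma_K}$, independent of $f$, that takes the summands to the coordinate axes and $U_q(f)$ to $U(f)$.
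\end{lemma}

\begin{proof}
Let $N$ be the normal closure of $K(\mu_p)$, and extend each $\tau\in\Sigma_K$ to an element of $G_\Q$. For $\chi\in\Hom(G_K,R)$ and $O\subseteq\Sigma_K$, define a character of $G_N$ by
\[
\chi_O(x)=\sum_{\tau\in O}\chi(\tau^{-1}x\tau).
\]
Let $W_1$ be the group of $\chi$ with $\chi_O=0$ for all $f$-cycles $O$. Let $W_2$ be the group of $\chi$ for which all these $\chi_O$ are unramified over every $q$ that is unramified in $N$. Only finitely many characters $G_N\to R$ have this last property, so $W_1$ has finite index in $W_2$.

We claim that $W(f)$ is a subgroup of finite index in $W_1$. Let $O$ be an $f$-cycle of length $e$, with $g$ as in the definition, and let $\tau\in O$. For $x\in G_N$, expanding $(xg)^e$ gives
\begin{equation}\label{eq:cycle}
\chi\big(\tau^{-1}(xg)^e\tau\big)=\chi_O(x)+\chi(\tau^{-1}g^e\tau).
\end{equation}
By the Chebotarev density theorem there are primes $\fP$, of arbitrarily large residue characteristic, whose Frobenius agrees with $xg$ on the normal closure of the field generated by $N$ and the fixed field of $\ker\chi$. The prime $v=\tau^{-1}\fP$ is then tame, it has $f(v)=0$ by Lemma~\ref{lem:zeros}(1), and the left side of \eqref{eq:cycle} is the value of $\chi$ at its Frobenius. If $\chi\in W(f)$, then \eqref{eq:cycle} vanishes for all $x$, so $\chi\in W_1$.

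Conversely, for $\chi\in W_1$, formula \eqref{eq:cycle} shows that $\chi(\tau^{-1}g^e\tau)$ depends only on $\tau$ and $g|_N$. These finitely many values vanish on a subgroup of finite index in $W_1$. That subgroup lies in $W(f)$, because by Lemma~\ref{lem:zeros}(1) almost every tame zero $v$ of $f$ gives an $f$-cycle $O(v,\fP)$, with $g$ a Frobenius element at $\fP$. This proves the claim.

For $q$ ramified in $N$ put $U_q(f)=\cI_q$. For any other $q$, choose $\fP\mid q$, with inertia group $I_\fP\subset G_N$. An element $a=(a_v)\in\cI_q$ defines characters
\[
a_\tau(x)=a_{\tau^{-1}\fP}(\tau^{-1}x\tau)\qquad(\tau\in\Sigma_K)
\]
of $I_\fP$, where $a_v=0$ if $v$ is not tame. Let $U_q(f)$ consist of the $a$ with $\sum_{\tau\in O}a_\tau=0$ for all $f$-cycles $O$. Since the set of $f$-cycles is $G_\Q$-stable, $W_2=\partial^{-1}\big(\bigoplus_qU_q(f)\big)$. As $\partial$ has finite cokernel, the first assertion follows. For the second, evaluate the $a_\tau$ at an element of $I_\fP$ that generates its tame quotient.
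\end{proof}

\begin{lemma}\label{lem:almost}
For almost all $q$ we have $\sigma U_q(f)\subseteq\bigoplus_{q'}U_{q'}(\sigma f)$, and likewise for $\sigma^{-1}$.
\end{lemma}

\begin{proof}
Put $V=\sigma\bigoplus_qU_q(f)$ and $V'=\bigoplus_{q'}U_{q'}(\sigma f)$. Both contain $\partial W(\sigma f)$ with finite index. Suppose that for infinitely many $q$ there is an $a_q\in\sigma U_q(f)$ outside $V'$. Then infinitely many of the $a_q$ are congruent modulo $V'$. Their supports are finite and pairwise disjoint. So among them are two, $a_{q_1}$ and $a_{q_2}$, whose supports have no residue characteristic in common. The group $V'$ contains $a_{q_1}-a_{q_2}$ and is stable under projection to each $\cI'_{q'}$. Hence it contains $a_{q_1}$, a contradiction.
\end{proof}

\subsection*{Separating sets}
Call $B\subseteq\Sigma_K$ \emph{separating} if every $U(f)$ is stable under multiplication by the indicator function of $B$. The next lemma is where admissibility is used.

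\begin{lemma}\label{lem:separating}
The only non-empty separating set is $\Sigma_K$.
\end{lemma}

\begin{proof}
The separating sets form a $G_\Q$-stable Boolean algebra. Its atoms are therefore the fibres of $\Sigma_K\to\Sigma_F$ for a subfield $F$, and we must show that $F=\Q$. Write $B_\tau$ for the atom containing $\tau$.

Suppose that $c_f$ takes values in $\{0,\pm1\}$. Its reduction modulo $p^r$ lies in $U(f)$. Since $p^r>\#\Sigma_K$, we get
\begin{equation}\label{eq:atom}
\sum_{\rho\in O\cap B_\tau}c_f(\rho)=0\qquad\text{for every $f$-cycle $O$ and every $\tau$.}
\end{equation}
Let $k$ be as in Definition~\ref{def:admissible}, and let $\varepsilon(\tau)=\pm1$ according to whether or not $\tau$ is the identity on $k$. For any function $c_0$ on $\Sigma_{K^+}$, the product $\varepsilon c_0$ is of the form $c_f$. This holds because $y/\bar y$ is a root of unity for every unit $y$ of the CM field $kK^+$. We apply \eqref{eq:atom} three times.

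First take $c_f=\varepsilon$ and let $g$ be any complex conjugation. Every pair $\{\tau,g\tau\}$ is an $f$-cycle, so $g\tau\in B_\tau$. Hence $F\subseteq K^+$.

Next suppose that the normal closure of $F$ has even degree. By condition (1) there is a $g\in G_\Q$ that acts on this normal closure as an element of order $2$, and on $k(\mu_p)$ as complex conjugation. Choose $\tau$ with $g\tau|_F\ne\tau|_F$, and let $O$ be its cycle under $g$. The function $\varepsilon$ alternates along $O$ and along its translates, so $O$ has even length and is an $f$-cycle for $c_f=\varepsilon$. But $O\cap B_\tau$ consists of the elements $g^{2i}\tau$, on which $\varepsilon$ is constant. This contradicts \eqref{eq:atom}. Hence $F\subseteq K^\odd$.

Finally suppose that $F\neq\Q$. By condition (2) there is an extension $F_1/F_0$ of prime degree inside $K^\odd$ with $FF_0=F_1$. Let $\Delta$ be the set of embeddings of $F_1$ over $F_0$. It has prime cardinality, so some $g\in G_{F_0}$ permutes it in a single cycle. By condition (1) we may take $g$ trivial on $k(\mu_p)$. Let $\tau$ be the inclusion of $K$ and let $O$ be its cycle under $g$. Let $c_0$ be the function on $\Sigma_{F_1}$ with value $1$ at $\tau|_{F_1}$, value $-1$ at $g\tau|_{F_1}$, and value $0$ elsewhere.

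On each translate $\gamma O$ the function $\varepsilon$ is constant. Moreover $\gamma O$ maps onto $\gamma\Delta$ with fibres of equal size, and $\gamma\Delta$ is either $\Delta$ or disjoint from it. So $O$ is an $f$-cycle for $c_f=\varepsilon c_0$. The elements of $\Delta$ are distinct on $F$, so $c_f$ equals $1$ on all of $O\cap B_\tau$. This again contradicts \eqref{eq:atom}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:link}]
Only finitely many groups $U(f)$ occur, and we choose one $f$ for each. Let $q$ be a large prime that splits completely in $K(\mu_{p^r})$, and identify the primes over $q$ with $\Sigma_K$ as in Lemma~\ref{lem:ramification}. Let $q'$ be the residue characteristic of $\phi(v)$ for one $v\mid q$. Since $\phi$ is a bijection, $q'$ is large as well. Let $B$ be the set of $v\mid q$ with $\phi(v)\mid q'$.

Let $f$ be one of the chosen characters, and let $a\in U_q(f)$. By Lemma~\ref{lem:almost}, the component $b$ of $\sigma a$ at $q'$ lies in $U_{q'}(\sigma f)$. By the same lemma, $\sigma^{-1}b\in U_q(f)$. Now $\sigma^{-1}b$ is the product of $a$ with the indicator function of $B$. So $B$ is separating, and by Lemma~\ref{lem:separating} it contains all primes over $q$.

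It follows that $[K:\Q]\le[K':\Q]$, and by symmetry the degrees are equal. Hence $q'$ splits completely in $K'$, and every prime over $q'$ is of the form $\phi(v)$ with $v\mid q$.
\end{proof}

\section{Descent to the quadratic subfields}\label{sec:descent}
Let $k$ be any imaginary quadratic subfield of $K$. The field $k^{(1)}$ is Galois over $\Q$ and contained in $K^{(1)}$. By a \emph{layer} of $k$ we mean a finite Galois extension $E$ of $\Q$ with $k\subseteq E\subseteq k^{(1)}$. For a layer $E$ put $L=KE$, and define
\[
E^\sigma=\Q(\sigma X(E))\subseteq L'.
\]

\begin{lemma}\label{lem:descent}
The field $E^\sigma$ is Galois over $\Q$. There is an isomorphism $h\mapsto h^\sigma$ from $\Gal(E/\Q)$ to $\Gal(E^\sigma/\Q)$, characterised by
\[
\sigma(h_*f)=h^\sigma_*(\sigma f)\qquad\text{for all } f\in X(E).
\]
\end{lemma}

\begin{proof}
Put $Y=\sigma X(E)$. Let $q$ be a large prime that splits completely in $L(\mu_{p^r})$, and let $q'$ be as in Theorem~\ref{thm:link}. The map $\phi$ is a bijection from the primes of $L$ over $q$ to the primes of $L'$ over $q'$. As $[L:\Q]=[L':\Q]$, the latter are totally split. By \eqref{eq:label},
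\begin{equation}\label{eq:scaled}
(\sigma f)(\phi(u))=\frac{\log q'}{\log q}\,f(u\cap E)\qquad(f\in X(E),\ u\mid q),
\end{equation}
with a factor that does not depend on $u$.

If $u_1\cap E=u_2\cap E$, every element of $Y$ takes the same value at $\phi(u_1)$ and $\phi(u_2)$. By Lemma~\ref{lem:zeros}(3), the embeddings $\tau(\phi(u_1),\fP)$ and $\tau(\phi(u_2),\fP)$ are then $Y$-equivalent, for $\fP\mid q'$. So there are at most $[E:\Q]$ equivalence classes, that is, $[E^\sigma:\Q]\le[E:\Q]$.

Now let $h\in\Gal(E/\Q)$, and choose $u_1$ and $u_2$ with $u_2\cap E=h(u_1\cap E)$. By \eqref{eq:scaled}, the map $\theta=\sigma h_*\sigma^{-1}$ satisfies $(\theta y)(\phi(u_2))=y(\phi(u_1))$ for all $y\in Y$. The same equality holds for the primes of $E^\sigma$ below $\phi(u_1)$ and $\phi(u_2)$. Infinitely many $q'$ occur, so Lemma~\ref{lem:embedding} shows that $\theta$ is induced by a unique automorphism $h^\sigma$ of $E^\sigma$.

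By uniqueness $h\mapsto h^\sigma$ is a homomorphism, and by \eqref{eq:generates} it is injective. Thus $\#\Aut(E^\sigma)\ge[E:\Q]\ge[E^\sigma:\Q]$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
Take $E=k$. Then $k^\sigma$ is a quadratic subfield of $K'$, and $X(k^\sigma)$ contains the plane $\sigma X(k)$. A real quadratic field has a unit with non-zero logarithm, so its space of characters is a line. Hence $k^\sigma$ is imaginary and $\sigma X(k)=X(k^\sigma)$. The inverse bijection is given by $\sigma^{-1}$.
\end{proof}

\begin{lemma}\label{lem:limit}
The map $E\mapsto E^\sigma$ is a bijection from the layers of $k$ to those of $k^\sigma$, and $\sigma X(E)=X(E^\sigma)$. The maps $h\mapsto h^\sigma$ combine to an isomorphism
\[
\bar\sigma\colon\Gal(k^{(1)}/\Q)\isom\Gal((k^\sigma)^{(1)}/\Q)
\]
that is compatible with $\sigma\colon G^1_K\isom G^1_{K'}$ under restriction.
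\end{lemma}

\begin{proof}
The map $E\mapsto E^\sigma$ preserves inclusions and degrees. By their characterisation, the maps $h\mapsto h^\sigma$ are compatible with inclusions. In particular $\Gal(E^\sigma/k^\sigma)\simeq\Gal(E/k)$, so $E^\sigma$ is a layer of $k^\sigma$. The construction for $\sigma^{-1}$ sends $E^\sigma$ to a field of the same degree, and this field contains $E$ by \eqref{eq:generates}. So the two constructions are mutually inverse, and $\sigma X(E)=X(E^\sigma)$. Finally, for $g\in G_K^1$ we have $\sigma(g_*f)=\sigma(g)_*(\sigma f)$ for all $f\in X(KE)$, since both actions are by conjugation. Hence $\sigma(g)|_{E^\sigma}=(g|_E)^\sigma$.
\end{proof}

\section{The field isomorphism}\label{sec:field}
\subsection*{Finite orbits}
Let $k$ be an imaginary quadratic field. The module $\Hom(G_k,\Z_p)$ is the sum of two eigenlines for $\Gal(k/\Q)$, which cut out the cyclotomic and the anticyclotomic $\Z_p$-extension. Let $M_0/k$ be the subextension of degree $p^2$ of the first, let $M_1/k$ be the subextension of degree $p$ of the second, and put $M=M_0M_1$. Then
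\[
\Gal(M_0/\Q)=\Gal(k/\Q)\times C
\]
with $C$ cyclic of order $p^2$, and $\Gal(M_1/\Q)$ is dihedral. So $\Gamma=\Gal(M/\Q)$ is not abelian. Let $\cS$ be the set of totally split tame primes of $M$.

\begin{theorem}\label{thm:core}
Let $\alpha$ be a linear automorphism of $X(M)$ that preserves the $\Q_p$-valued characters. Suppose that $\alpha h_*=\bar\alpha(h)_*\alpha$ for all $h\in\Gamma$, where $\bar\alpha$ is an automorphism of $\Gamma$ that induces the identity on $\Gal(M_0/\Q)$. Suppose also that for almost all $v\in\cS$ there is a $v'\in\cS$ with
\begin{equation}\label{eq:step}
(\alpha f)[v']=f[v]\qquad\text{for all }f\in X(M).
\end{equation}
Then any $v,v'\in\cS$ that satisfy \eqref{eq:step} lie over the same rational prime.
\end{theorem}

The proof takes two lemmas. Let $e_v$ be the linear form $f\mapsto f[v]$ on $X(M)$, so that \eqref{eq:step} reads $e_{v'}=e_v\circ\alpha^{-1}$.

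\begin{lemma}\label{lem:periodic}
For almost all $v\in\cS$ there is an $i>0$ with $e_v\circ\alpha^i=e_v$.
\end{lemma}

\begin{proof}
Some power $\alpha^j$ with $j>0$ commutes with $\Gamma$. Since $\Gamma$ is not abelian and acts faithfully, $X(M)$ has an irreducible constituent of dimension at least $2$. An eigenspace $Y$ of $\alpha^j$ in the corresponding isotypic component is $\Gamma$-stable, so $\dim Y\ge2$.

For a linear form $e$ on $X(M)$, let $\cS(e)$ be the set of $v\in\cS$ such that $e_v=e\circ\alpha^i$ for some $i\in\Z$. Choose a non-zero $f\in Y$ with $e(f)=0$. Then $e\circ\alpha^i$ vanishes on $\alpha^{-s}f$ whenever $s\equiv i\bmod j$. So every $v\in\cS(e)$ is a zero of one of the characters $f,\alpha^{-1}f,\dots,\alpha^{1-j}f$. By Lemma~\ref{lem:zeros}(2), the set $\cS(e)$ is finite.

Let $T$ be the finite set of primes in $\cS$ for which \eqref{eq:step} has no solution $v'$. Let $v$ lie outside the finite set $\bigcup_{t\in T}\cS(e_t)$. Then $\cS(e_v)$ does not meet $T$. By induction, each $e_v\circ\alpha^{-i}$ with $i\ge0$ equals $e_{v_i}$ for some $v_i\in\cS(e_v)$. Two of these forms must coincide.
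\end{proof}

Let $Z$ be the space of functions $\Gal(M_0/\Q)\to\Q$ that change sign under complex conjugation and have sum zero on each coset of the subgroup of order $p$ of $C$. Since $M_0$ is a CM field, each of them is $c_f$ for some $f\in X(M_0)$. In this way we regard $Z$ as a $\Q$-subspace of $X(M_0)$. Its dimension is $p(p-1)\geq 6$.

\begin{lemma}\label{lem:scalar}
There are $\zeta\in\Q_p^\times$ and $h\in C$ such that $\alpha f=\zeta\,h_*f$ for all $f\in Z$.
\end{lemma}

\begin{proof}
The map $\alpha$ preserves $X(M_0)=X(M)^{\Gal(M/M_0)}$, and commutes there with $\Gal(M_0/\Q)$. The $\Cp$-span of $Z$ is the image of an idempotent of $\Q[\Gal(M_0/\Q)]$ on $X(M_0)$. It is therefore $\alpha$-stable, and it is spanned by the space $Z_0$ of its $\Q_p$-valued elements, which has dimension $p(p-1)$ over $\Q_p$. The algebra $\Q_p[C]$ acts on $Z_0$ through its quotient $\Q_p(\mu_{p^2})$, and $Z_0$ is a line over this field. Hence $\alpha$ acts on $Z_0$ as some $\lambda\in\Q_p(\mu_{p^2})^\times$.

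By Lemmas~\ref{lem:periodic} and~\ref{lem:zeros}(2), there are $v\in\cS$ and $i>0$ such that $e_v\circ\alpha^i=e_v$ and $e_v(Z_0)\ne0$. Then $e_v$ vanishes on $(\lambda^i-1)Z_0$, which forces $\lambda^i=1$. The group of roots of unity in $\Q_p(\mu_{p^2})$ is $\mu_{p-1}\times\mu_{p^2}$. The first factor lies in $\Q_p$, and the second is the image of $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Let $v\mid q$ and $v'\mid q'$ satisfy \eqref{eq:step}. Put $u=v\cap M_0$ and $u'=h^{-1}(v'\cap M_0)$. By Lemma~\ref{lem:scalar} there is a $\kappa\in\Q_p^\times$ with $f(u')=\kappa f(u)$ for all $f\in Z$.

For non-zero $f\in Z$, formula \eqref{eq:value} gives $f(u)=\log x_f$, where $x_f=\prod_\tau(\tau\pi_u)^{c_f(\tau)}\in\cU$. The divisor of $x_f$ is supported over $q$, and it is non-zero because $u$ is totally split. In particular $f(u)\neq0$. Likewise $f(u')=\log x'_f$, where the divisor of $x_f'$ is supported over $q'$.

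Choose $f_1,f_2,f_3\in Z$ linearly independent over $\Q$. Then the numbers $f_i(u)$ are linearly independent over $\Q$, and the matrix
\[
\begin{pmatrix} f_1(u)&f_2(u)&f_3(u)\\ f_1(u')&f_2(u')&f_3(u')\end{pmatrix}
\]
has entries in $\cL$ and rank $1<6/5$. Theorem~\ref{thm:WM}, which in this case is the six exponentials theorem, shows that $\kappa\in\Q$. Hence $x'_{f_1}=x_{f_1}^\kappa$ in $\cU$. Comparing divisors gives $q=q'$.
\end{proof}

\subsection*{Construction of $\iota$}
\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
Assume that $k^\sigma=k$. Then $\bar\sigma$ is an automorphism of $\Gal(k^{(1)}/\Q)$. It preserves the Sylow subgroup $G_k^1$ and the two eigenlines in $\Hom(G^1_k,\Z_p)$. Hence $M_0^\sigma=M_0$ and $M^\sigma=M$. By Lemmas~\ref{lem:local} and~\ref{lem:limit} we have $\ell\circ\bar\sigma=\ell$ on the image of $G_K^1$ in $G_k^1$. This image is open, so the equality holds on all of $G_k^1$. Thus $\bar\sigma$ induces the identity on $\Gal(M_0/\Q)$.

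Let $\alpha$ be the automorphism of $X(M)$ induced by $\sigma$. It preserves the $\Q_p$-valued characters. We check the last hypothesis of Theorem~\ref{thm:core}. Let $u$ be a prime of $KM$ with $v=u\cap M\in\cS$, and put $v'=\phi(u)\cap M$. Then \eqref{eq:step} holds by \eqref{eq:label}. We claim that $v'\in\cS$ for almost all such $u$.

If $v'$ is not totally split, it is fixed by $h^\sigma$ for some $h\neq1$ in $\Gamma$. By \eqref{eq:step}, $v$ is then a zero of $h_*f-f$ for every $f\in X(M)$. As $\Gamma$ acts faithfully, Lemma~\ref{lem:zeros}(2) shows that this happens for only finitely many $v$. Next, suppose that the rational prime below $v$ is unramified in $K$. Then the inertia group of $u\cap K$ maps onto that of $v\cap k$ in $G_k^1$, which is non-trivial by Lemma~\ref{lem:GW}. By Lemmas~\ref{lem:local} and~\ref{lem:limit}, the prime $v'\cap k$ ramifies in $k^{(1)}$. It does not divide $p$, so it is tame. This proves the claim.

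Theorem~\ref{thm:core} now shows that for almost all $q$ that split completely in $M(\mu_p)$, the map $\phi$ sends the primes of $K$ over $q$ to primes over $q$.

Let $L$ be a finite extension of $K$ inside $K^{(m)}$. Infinitely many of these $q$ split completely in both $L$ and $L'$. For a prime $v$ of $L$ over such a $q$ we have $N\phi(v)=q=Nv$, so \eqref{eq:label} becomes
\[
(\sigma f)(\phi(v))=f(v)\qquad\text{for all } f\in X(L).
\]
By \eqref{eq:generates} and Lemma~\ref{lem:embedding}, there is a unique embedding $\iota_L\colon L\to L'$ that induces $\sigma$ on $X(L)$. It is an isomorphism, since the degrees are equal. By uniqueness the $\iota_L$ are compatible, so they define an isomorphism $\iota\colon K^{(m)}\isom K'^{(m)}$ with $\iota(K)=K'$.

If $L/K$ is Galois and $g\in G_K^{m+2}$, the embeddings $\iota_Lg$ and $\sigma(g)\iota_L$ induce the same map on $X(L)$, so they are equal. Hence $\sigma(g)$ acts on $K'^{(m)}$ as $\iota g\iota^{-1}$. If $m=\infty$, any isomorphism with this property induces $\sigma$ on every $X(L)$, so it restricts to $\iota_L$ on $L$. This proves uniqueness.
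\end{proof}

\begin{proof}[Proof of the Corollary]
Put $k=\Q(\sqrt{-p})\subseteq\Q(\mu_p)$, $K=Fk$ and $K'=F'k$. The prime $p$ has ramification index $2$ in the normal closure of $K$, so this closure meets $\Q(\mu_p)$ in $k$. Also $K^\odd=F^\odd$. Hence $K$ is admissible, and so is $K'$. An isomorphism between the two given groups restricts to an isomorphism $\sigma\colon G_K^3\isom G_{K'}^3$ of their Sylow $p$-subgroups.

Suppose that $k^\sigma\ne k$. Then $k^\sigma\not\subseteq\Q(\mu_p)$, so there is a prime $q'\equiv1\bmod p$ that is inert in $k^\sigma$ and unramified in $K'$. Its inertia group in $G^1_{k^\sigma}$ is the $p$-part of $\mathbb{F}_{q'^2}^\times$, which is non-trivial and fixed by Frobenius. So it is central in $\Gal((k^\sigma)^{(1)}/\Q)$. By Lemmas~\ref{lem:local} and~\ref{lem:limit}, the inertia group of some prime of $k$ over a prime $q\neq p$ contains a non-trivial central element of $\Gal(k^{(1)}/\Q)$.

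If $q$ splits in $k$, this element lies in the inertia groups of both primes over $q$, contradicting Lemma~\ref{lem:GW}. If $q$ is inert in $k$, then $q^2\equiv1$ and $q\not\equiv1\bmod p$. Frobenius acts on the inertia group as the $q$-th power map, which then fixes only the identity. This is again a contradiction, so $k^\sigma=k$.

The proof of Theorem~\ref{thm:main}(2) now gives an isomorphism $\iota\colon K\isom K'$ that induces $\sigma$ on $X(K)$. Because $\sigma$ extends to the given groups, it intertwines the actions of $\Gal(K/F)$ on $X(K)$ and of $\Gal(K'/F')$ on $X(K')$. By \eqref{eq:generates} we get $\iota\,\Gal(K/F)\,\iota^{-1}=\Gal(K'/F')$, that is, $\iota(F)=F'$.
\end{proof}

\begin{remark}\label{rem:limits}
The hypothesis $k^\sigma=k$ is needed in order to iterate $\alpha$ in Lemma~\ref{lem:periodic}. Without it, the anticyclotomic characters $f$ of $k$ and $f'$ of $k^\sigma$ still satisfy
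\[
f[v_1]\,f'[\phi(v_2)]=f[v_2]\,f'[\phi(v_1)]
\]
for all tame primes $v_1$ and $v_2$ of $K$. These are relations of degree four between $p$-adic logarithms, and we do not know how to exclude them with Theorem~\ref{thm:WM}. For totally real $K$ the difficulty is of a different kind. There Leopoldt's conjecture says that $X(L)=\Cp\,\ell$ for all finite $L\subset K^{(\infty)}$, in which case \eqref{eq:label} carries no information.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AT} E.~Artin and J.~Tate, \emph{Class field theory}, AMS Chelsea Publishing, 2008.

\bibitem{CdSLMS} G.~Cornelissen, B.~de~Smit, X.~Li, M.~Marcolli and H.~Smit, \emph{Characterization of global fields by Dirichlet $L$-series}, Res. Number Theory \textbf{5} (2019), Art.~7.

\bibitem{Das} S.~Dasgupta, \emph{Ranks of matrices of logarithms of algebraic numbers I: the theorems of Baker and Waldschmidt--Masser}, arXiv:2303.02037.

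\bibitem{Ems} M.~Emsalem, \emph{Sur les id\'eaux dont l'image par l'application d'Artin dans une $\Z_p$-extension est triviale}, J. Reine Angew. Math. \textbf{382} (1987), 181--198.

\bibitem{Gas} F.~Ga{\ss}mann, \emph{Bemerkungen zur vorstehenden Arbeit von Hurwitz}, Math. Z. \textbf{25} (1926), 665--675.

\bibitem{KS} I.~Karshon and M.~Shusterman, \emph{Pro-$\ell$-by-cyclotomic and tamely ramified variants of the Neukirch-Uchida Theorem}, arXiv:2601.01251.

\bibitem{KP} P.~Koymans and C.~Pagano, \emph{Two-step nilpotent extensions are not anabelian}, arXiv:2301.10342.

\bibitem{Neu} J.~Neukirch, \emph{Kennzeichnung der $p$-adischen und der endlichen algebraischen Zahlk\"orper}, Invent. Math. \textbf{6} (1969), 296--314.

\bibitem{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem{Ona} M.~Onabe, \emph{On the isomorphisms of the Galois groups of the maximal abelian extensions of imaginary quadratic fields}, Natur. Sci. Rep. Ochanomizu Univ. \textbf{27} (1976), 155--161.

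\bibitem{ST} M.~Sa\"idi and A.~Tamagawa, \emph{The $m$-step solvable anabelian geometry of number fields}, arXiv:1909.08829.

\bibitem{Shi1} R.~Shimizu, \emph{The pro-$\mathcal{C}$ anabelian geometry of number fields}, arXiv:2303.02931.

\bibitem{Shi2} R.~Shimizu, \emph{The pro-$p$ anabelian geometry of number fields with a complex prime}, arXiv:2612.29355.

\bibitem{Smit} H.~Smit, \emph{$L$-series and isomorphisms of number fields}, arXiv:1901.06198.

\bibitem{Uch} K.~Uchida, \emph{Isomorphisms of Galois groups}, J. Math. Soc. Japan \textbf{28} (1976), 617--620.

\bibitem{Wal} M.~Waldschmidt, \emph{Transcendance et exponentielles en plusieurs variables}, Invent. Math. \textbf{63} (1981), 97--127.

\end{thebibliography}

\end{document}
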